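# Quasi-isometric embeddability of right-angled Artin groups is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a two-dimensional right-angled Artin group $A$ such that no algorithm decides whether $A$ quasi-isometrically embeds in a given two-dimensional right-angled Artin group. For targets whose defining graph has girth at least five, we also give an exact combinatorial criterion for quasi-isometric embeddability, and show that it coincides with coarse embeddability. An embedding of extension graphs does not suffice, which answers a question of Bader, Bensaid and Petyt. Along the way we extend Huang's quasiflat theorem to coarse embeddings.

## 1. Introduction

For a finite simplicial graph $\Gamma$, the right-angled Artin group $A_\Gamma$ is generated by the vertices of $\Gamma$, subject to the relations that adjacent vertices commute. The *extension graph* $\Gamma^e$ has as vertices the conjugates of these generators, distinct conjugates being adjacent when they commute.

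An *embedding* of graphs is an injective map preserving adjacency. Its image need not be an induced subgraph. A nonempty graph is *leafless* if every vertex has degree at least two. A *coarse embedding* is a Lipschitz map $F$ such that $d(Fx,Fy)\to\infty$ uniformly as $d(x,y)\to\infty$.

### Previous results

If $\Lambda$ is triangle-free, Kim and Koberda [KK] proved that $A_\Gamma$ is a subgroup of $A_\Lambda$ exactly when $\Gamma$ is an induced subgraph of $\Lambda^e$. Casals-Ruiz [C] proved that this condition is decidable. Measurable embeddability into square-free targets is also decidable [AGH]. For atomic graphs, quasi-isometry of the groups is equivalent to isomorphism of the graphs [BKS1].

The strongest results on quasi-isometric embeddings are due to Bader, Bensaid and Petyt.

- If $\Gamma$ is leafless and $\Lambda$ has girth at least five, a quasi-isometric embedding $A_\Gamma\to A_\Lambda$ induces an embedding $\Gamma^e\to\Lambda^e$ [BBP1].
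- For cycles with $m,n\ge4$, the group $A_{C_m}$ quasi-isometrically embeds in $A_{C_n}$ exactly when $m=n$ or $m=n+p(n-4)+q(n-2)$ with $p\ge1$, $q\ge0$ [BBP2].
- A two-dimensional $A_\Gamma$ quasi-isometrically embeds in $F_2\times F_2$ exactly when $\Gamma$ is bipartite [BBP3]. The existence of these embeddings is due to Rull.

In [BBP2] they ask two questions aimed at a general classification. Which natural conditions on an embedding $\Gamma^e\to\Lambda^e$ produce a quasi-isometric embedding $A_\Gamma\to A_\Lambda$? Is the existence of an embedding $\Gamma^e\to\Lambda^e$ already enough?

### New results

Our main theorem shows that no effective classification exists, even in dimension two and with a fixed source.

**Theorem A.** *There is a graph $\Gamma$ of girth five, with 490 vertices, such that no algorithm decides, given a finite graph $\Lambda$ of girth five, whether $A_\Gamma$ quasi-isometrically embeds in $A_\Lambda$. The same holds for coarse embeddings, for isometric embeddings of the standard word metrics, and for graph embeddings $\Gamma^e\to\Lambda^e$.*

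There is nevertheless an exact criterion. Write $g\cdot u=gug^{-1}$. Say that an embedding $f:\Gamma^e\to\Lambda^e$ has *finite local complexity* if, for every finite $K\subset\Gamma^e$, the maps
$$K\to\Lambda^e,\qquad u\mapsto f(g\cdot u)\qquad(g\in A_\Gamma)$$
fall into finitely many $A_\Lambda$-orbits.

**Theorem B.** *Let $\Gamma$ be leafless and let $\Lambda$ have girth at least five. The following are equivalent.*

1. *$A_\Gamma$ coarsely embeds in $A_\Lambda$.*
2. *$A_\Gamma$ quasi-isometrically embeds in $A_\Lambda$.*
3. *$A_\Gamma$ admits a bi-Lipschitz embedding in $A_\Lambda$.*
4. *There is an embedding $\Gamma^e\to\Lambda^e$ of finite local complexity.*

This answers the first question for these targets. It also shows that, for $n\ge5$, the classification for cycles in [BBP2] holds for coarse embeddings. Remark 5.3 reduces every $\Gamma$ containing a cycle to the leafless case. We do not obtain a criterion for targets containing triangles or squares.

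The answer to the second question is no.

**Theorem C.** *There are leafless graphs $\Gamma,\Lambda$ of girth five such that $\Gamma^e$ embeds in $\Lambda^e$, but $A_\Gamma$ does not even coarsely embed in $A_\Lambda$.*

To handle coarse embeddings we prove the following. An *orthant* is a convex subcomplex isomorphic to $[0,\infty)^n$.

**Theorem D.** *The image of a coarse embedding of $\mathbb Z^n$ in an $n$-dimensional CAT(0) cube complex is at finite Hausdorff distance from a finite union of orthants.*

For quasi-isometric embeddings this is Huang's theorem [H], preceded in dimension two by [BKS2].

We take the use of supports of homology classes from [BKS2, H]. Detecting lines by the branching of flats follows [BKS1, BBP1]. Shortcuts, and the building of a map one copy of $\Gamma$ at a time, come from [BBP2]. Section 5 is a non-equivariant version of the technique of passing to high powers, as in [CLM, KK]. The only substantial external input to our proofs is the undecidability of the domino problem on surface groups [ABM].

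## 2. Preliminaries

Vertices of CAT(0) cube complexes carry the edge-path metric. The distance between two convex subcomplexes is the number of hyperplanes separating them. Finitely many pairwise intersecting convex subcomplexes have a common vertex (the Helly property).

We write $\sim$ for adjacency, $\operatorname{lk}$ and $\operatorname{st}$ for links and closed stars in a defining graph, and $\operatorname{St}$ for closed stars in an extension graph. The edges of $\Gamma^e$ are the translates of the edges of $\Gamma\subset\Gamma^e$. The *type* of $g\cdot s$ is $s$. Taking types is an adjacency-preserving retraction $\Gamma^e\to\Gamma$.

Let $X_\Gamma$ be the CAT(0) cube complex whose 1-skeleton is the Cayley graph of $A_\Gamma$. The *direction* of the edge $(g,gs)$ is the vertex $g\cdot s$ of $\Gamma^e$. Opposite sides of a square have the same direction. Thus hyperplanes have directions, and crossing hyperplanes have adjacent directions. For $u$ of type $s$, put
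$$P_u=\{g:g\cdot s=u\}.$$
This is a coset of the centraliser $\langle s\rangle\times A_{\operatorname{lk}(s)}$. We identify it with the convex subcomplex it spans.

Suppose that $c$ assigns an element of some group to each vertex of $\Gamma^e$, with commuting values on adjacent vertices. As $X_\Gamma$ is simply connected, there is a unique map $\rho$ on $A_\Gamma$ with
$$\rho(1)=1,\qquad \rho(gs)=\rho(g)\,c(g\cdot s).$$
We call $\rho$ the *integral* of $c$. Let $x_u:A_\Gamma\to\mathbb Z$ be the integral of the indicator function $\delta_u$. The hyperplanes of direction $u$ correspond to the partitions $\{x_u\le n\}\sqcup\{x_u>n\}$. This gives the following two facts.

**(P1)** The map $x=(x_u)_u$ embeds $A_\Gamma$ isometrically in $\ell^1(\Gamma^e)$. If $g\in P_u$, then $x(u^bg)=x(g)+b\delta_u$.

**(P2)** A hyperplane of direction $u$ meets $P_v$ if and only if $u\in\operatorname{St}(v)$. If $u\notin\operatorname{St}(v)$, then $x_u$ has a constant value $x_u[v]$ on $P_v$. If $v\sim v'$, then $P_v\cap P_{v'}\ne\emptyset$, so $x_u[v]=x_u[v']$ whenever both are defined.

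A *gallery* is a sequence $g_0,\dots,g_k$ with $g_i=g_{i-1}s_i^{a_i}$, where $s_i\in\Gamma$ and $a_i\ne0$. Its directions are $u_i=g_i\cdot s_i$. The gallery and the word $s_1^{a_1}\cdots s_k^{a_k}$ are *reduced* if there are no $i<j$ with $s_i=s_j$ and $s_l\sim s_i$ for all $i<l<j$. The normal form theorem [HM] gives:

**(P3)** Any two elements are joined by a reduced gallery, whose word is unique up to interchanging consecutive commuting syllables. A reduced gallery has distinct directions and satisfies $d(g_0,g_k)=\sum|a_i|$.

Now suppose that $\Lambda$ has girth at least five.

**(P4)** The graph $\Lambda^e$ has girth at least five [KK]. In particular, two distinct vertices have at most one common neighbour.

**(P5)** An element of $A_\Lambda$ fixing a vertex $w\in\Lambda^e$ and two distinct neighbours of $w$ is a power of $w$. Hence a cycle in $\Lambda^e$ has trivial pointwise stabiliser.

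To see (P5), note that the centraliser of $w$ is the product of $\langle w\rangle$ and a free group. The two neighbours are non-commuting elements of that free group.

## 3. Coarsely embedded flats

In Sections 3 and 4, an *$n$-cycle* is a locally finite cellular cycle with coefficients in $\mathbb Z/2$. Its support $|z|$ is the union of its cubes. The first lemma is a standard piece of coarse topology.

**Lemma 3.1.** *Let $X,Y$ be CAT(0) cube complexes of dimension at most $n$, with $X$ of bounded valence. Let $F:X^{(0)}\to Y^{(0)}$ be a coarse embedding. There are a constant $D$ and an injective additive map $F_\#$ on $n$-cycles such that $|F_\#z|$ and $F(|z|)$ are at Hausdorff distance at most $D$ for every $z\neq0$.*

*Proof.* The convex hull of a finite set of vertices is a finite contractible subcomplex, of diameter at most the sum of the pairwise distances. For a cube $c$ of $X$, let $K(c)$ be the hull of the images of its vertices. The acyclic carrier theorem gives a chain map $F_\#$ carried by $K$. Each bounded set meets only finitely many $K(c)$, so $F_\#$ extends to locally finite chains. Moreover, $|F_\#z|$ lies uniformly close to $F(|z|)$.

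Put $Y_0=\bigcup K(c)$. Choose $\bar F:Y_0^{(0)}\to X^{(0)}$ with $d(F\bar Fy,y)$ uniformly bounded. Since $F$ is a coarse embedding, $\bar F$ sends adjacent vertices uniformly close together, and $\bar FF$ is at bounded distance from the identity. As above, $\bar F$ gives a chain map $\bar F_\#$ on $Y_0$.

For some $R$, both $\bar F_\#F_\#$ and the identity are carried by the assignment sending $c$ to the hull of its $R$-neighbourhood. These hulls have uniformly bounded diameter. So the two maps are chain homotopic, also on locally finite chains. Since $X$ has no $(n+1)$-cubes, $\bar F_\#F_\#z=z$ for every $n$-cycle $z$. Thus $F_\#$ is injective, and $|z|$ lies uniformly close to $\bar F(|F_\#z|)$. Applying $F$ finishes the proof. ∎

An edge path is *straight* if consecutive edges are distinct and do not span a square. Such a path is convex. Its successive hyperplanes $H_i$ are pairwise disjoint, and the hyperplanes separating $H_i$ from $H_j$ are exactly those with intermediate indices.

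Call two straight rays *equivalent* if they cross infinitely many common hyperplanes. By the preceding paragraph, they then cross the same sequence of hyperplanes after initial segments are deleted. In particular they are at finite Hausdorff distance. For inequivalent rays, counting hyperplanes gives
$$d(r(t),r'(t'))\ge t+t'-O(1).\tag{1}$$
We call the equivalence classes *ideal vertices*. Write $e\perp e'$ if $e$ and $e'$ have representatives such that every hyperplane of the first crosses every hyperplane of the second. For a subcomplex $S$, let $E(S)$ be the set of ideal vertices represented by rays in $S$.

**Proposition 3.2.** *Let $Y$ be an $n$-dimensional CAT(0) cube complex. Let $S$ be the support of an $n$-cycle, at finite Hausdorff distance from the image of a coarse embedding $F:\mathbb Z^n\to Y$. Then:*

(a) *Every edge of $S$ lies on a straight line in $S$.*

(b) *$E(S)$ is finite. It contains the class of every straight ray that crosses infinitely many hyperplanes meeting $S$.*

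(c) *$S$ is at finite Hausdorff distance from a finite union of orthants.*

(d) *If $n=2$, every $e\in E(S)$ satisfies $e\perp e'$ for at least two elements $e'\in E(S)$.*

*Proof.* Let $c$ be an $n$-cube of $S$ and $H$ one of its hyperplanes. By the cycle condition, each facet of $c$ parallel to $H$ lies in another $n$-cube of $S$. Continuing across opposite facets gives a bi-infinite *row* of cubes in $S$. All of them share the $n-1$ hyperplanes of $c$ other than $H$. The edge paths running along the row are straight, since otherwise the flag condition would give an $(n+1)$-cube. This proves (a).

Let $F$ be $L$-Lipschitz. Choose $\bar F:S^{(0)}\to\mathbb Z^n$ with $d(F\bar Fy,y)$ bounded. It sends adjacent vertices to points at distance at most some $L'$. Suppose that $r_1,\dots,r_m$ are pairwise inequivalent straight rays in $S$. The points $\bar F(r_i(t))$ lie in a ball of radius $L't+O(1)$. By (1), their pairwise distances are at least $2t/L-O(1)$. Comparing volumes as $t\to\infty$ gives $m\le(LL'+1)^n$. So $E(S)$ is finite.

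Straight lines with the same pair of ideal vertices cross the same sequence of hyperplanes. Hence there is a finite set $\mathcal R$ of straight lines in $S$ such that every row crosses the same sequence as a member of $\mathcal R$. Every hyperplane meeting $S$ crosses a member of $\mathcal R$. This proves (b).

For each $e\in E(S)$ choose a representative in $S$, with hyperplanes $H^e_1,H^e_2,\dots$. After deleting initial segments, these sequences are disjoint, and for each $e$ every member of $\mathcal R$ crosses either all of the $H^e_i$ or none of them. The remaining hyperplanes meeting $S$ form a finite set $\mathcal H_0$.

An $n$-cube of $Y$ is determined by its $n$ hyperplanes, because a hyperplane separating two such cubes would cross all $n$. Moving along rows shows that each of the following operations turns an $n$-cube of $S$ into an $n$-cube of $S$:

- replacing a hyperplane $H^e_i$ by any $H^e_j$;
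- replacing any one hyperplane by $H^e_1$, where $e$ is either of the two distinct ideal vertices of a corresponding row.

This proves (d). It also shows that the $n$-cubes of $S$ fall into finitely many families
$$\{(H^{e_1}_{i_1},\dots,H^{e_k}_{i_k},K_{k+1},\dots,K_n): i_1,\dots,i_k\ge1\},\qquad K_j\in\mathcal H_0.$$
The cubes of a family fit together along rows to form a copy of $[0,\infty)^k\times[0,1]^{n-k}$. Its coordinate paths are straight, so it is locally convex and hence convex.

Applying the second operation $n-k$ times gives an orthant of $S$ whose ideal vertices include $e_1,\dots,e_k$. Increasing $i_1,\dots,i_k$ crosses the same hyperplanes in the family and in that orthant. So the family stays within bounded distance of the orthant. This proves (c). ∎

**Proof of Theorem D.** Apply Lemma 3.1 to the fundamental cycle of $\mathbb R^n$, and then Proposition 3.2(c). ∎

## 4. Coarse embeddings induce embeddings of extension graphs

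Throughout Sections 4 and 5, $\Gamma$ is leafless and $\Lambda$ has girth at least five. Say that a map $F:A_\Gamma\to A_\Lambda$ *carries* $f:\Gamma^e\to\Lambda^e$ if there is a constant $D$ such that
$$d(F(g),P_{f(u)})\le D\qquad\text{for all }u\in\Gamma^e,\ g\in P_u.$$

**Theorem 4.1.** *Every coarse embedding $F:A_\Gamma\to A_\Lambda$ carries an embedding $f:\Gamma^e\to\Lambda^e$.*

*Proof.* By Lemma 3.1 with $n=3$, the group $\mathbb Z^3$ does not coarsely embed in $X_\Lambda$. So $\Gamma$ is triangle-free. Apply Lemma 3.1 to $F$ with $n=2$, obtaining $F_\#$ and $D$.

*Step 1: ideal vertices of $X_\Lambda$.* For $w\in\Lambda^e$ and $h\in P_w$, the rays $(w^{\pm n}h)_{n\ge0}$ define ideal vertices $w^\pm$ that do not depend on $h$. Call these *standard*. There are countably many of them.

Suppose that $e$ is nonstandard and $e\perp e'$. Every representative of $e$ has edges of at least two directions. For suitable representatives, all these directions are adjacent to all directions of $e'$. By (P4), the representative of $e'$ has a single direction $w$, and $w$ is determined by $e$. Thus:

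$(*)$ *The $\perp$-neighbours of a nonstandard ideal vertex are contained in a single pair $\{w^+,w^-\}$.*

*Step 2: branching.* Fix $u\in\Gamma^e$. Then $P_u=T\times\mathbb R$, where $T$ is a regular tree of valence at least four. Fix a vertex $o\in T$. For distinct ends $\alpha,\beta$ of $T$, put
$$\ell_u=\{o\}\times\mathbb R,\qquad \Pi_\alpha=[o,\alpha)\times\mathbb R,\qquad \Pi_{\alpha\beta}=(\alpha,\beta)\times\mathbb R.$$
Let $S_{\alpha\beta}$ be the support of $F_\#[\Pi_{\alpha\beta}]$. Proposition 3.2 applies to it.

For $Z\subset P_u$, let $I(Z)$ be the set of ideal vertices whose rays lie in a bounded neighbourhood of $F(Z)$. Since $F$ is a coarse embedding, for distinct $\alpha,\beta,\gamma$ we have
$$I(\Pi_\alpha)\cap I(\Pi_\beta)=I(\ell_u),\qquad I(\Pi_{\alpha\beta})\cap I(\Pi_{\alpha\gamma})=I(\Pi_\alpha).\tag{2}$$

Also $|I(\ell_u)|\le2$. Indeed, a straight ray near $F(\ell_u)$ pulls back to an unbounded sequence in $\ell_u$ with bounded steps. This sequence passes uniformly near every point of one half of $\ell_u$. Two rays associated with the same half are equivalent by (1).

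The identity $[\Pi_{\alpha\beta}]=[\Pi_{\alpha\gamma}]+[\Pi_{\beta\gamma}]$ gives $S_{\alpha\beta}\subset S_{\alpha\gamma}\cup S_{\beta\gamma}$. By Proposition 3.2(b), $E(S_{\alpha\beta})\subset E(S_{\alpha\gamma})\cup E(S_{\beta\gamma})$. Then (2) gives
$$E(S_{\alpha\beta})\subset I(\Pi_\alpha)\cup I(\Pi_\beta).\tag{3}$$

*Step 3: generic planes.* Call $\alpha$ *generic* if every standard element of $I(\Pi_\alpha)$ belongs to $I(\ell_u)$. By (2), all but countably many ends are generic. Let $\alpha\neq\beta$ be generic and put $S=S_{\alpha\beta}$.

By (3), the standard elements of $E(S)$ lie in $I(\ell_u)$, so there are at most two of them. By Proposition 3.2(d), $E(S)$ has at least three elements, so one is nonstandard. Its two neighbours form a pair $w^\pm$, by $(*)$. Hence
$$I(\ell_u)=\{w^+,w^-\}.$$
In particular, $w$ does not depend on $\alpha,\beta$. Define $f(u)=w$.

The same argument shows that every nonstandard $e\in E(S)$ satisfies $e\perp w^\pm$. So every element of $E(S)$ has a representative with all directions in $\operatorname{St}(w)$. By Proposition 3.2(a) and (P2), every hyperplane meeting $S$ separates two hyperplanes meeting $P_w$. It therefore meets $P_w$ itself.

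The two directions of a square of $S$ are thus adjacent vertices of $\operatorname{St}(w)$. There are no triangles, so one of them is $w$, and the square lies in $P_w$. Hence $S\subset P_w$. The planes $\Pi_{\alpha\beta}$ with $\alpha,\beta$ generic cover $P_u$, so $F(P_u)$ lies within distance $D$ of $P_{f(u)}$.

*Step 4: $f$ is an embedding.* If $f(u)=f(v)$, then some ray lies near both $F(\ell_u)$ and $F(\ell_v)$. So an unbounded subset of $\ell_u$ lies within bounded distance of $\ell_v$. Then $x_u$ is unbounded on $\ell_v$, which forces $u=v$.

If $u\sim v$, then $\ell_u$ lies within bounded distance of $P_v$. So a ray representing $f(u)^+$ lies within bounded distance of $P_{f(v)}$. Thus $x_{f(u)}$ is nonconstant on $P_{f(v)}$. By (P2) and injectivity, $f(u)\sim f(v)$. ∎

## 5. From extension graphs to bi-Lipschitz embeddings

**Lemma 5.1.** *An embedding $f:\Gamma^e\to\Lambda^e$ has finite local complexity if and only if it is carried by a Lipschitz map.*

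*Proof.* Suppose that an $L$-Lipschitz map $F$ carries $f$ with constant $D$. The vertex $w=F(g)^{-1}\cdot f(g\cdot u)$ satisfies $d(1,P_w)\le D+L\,d(1,P_u)$. For fixed $u$, this leaves finitely many possibilities for $w$. So $f$ has finite local complexity.

Conversely, suppose that $f$ has finite local complexity. Choose $F(g)$ so that the maps
$$\phi_g:\Gamma\to\Lambda^e,\qquad \phi_g(s)=F(g)^{-1}\cdot f(g\cdot s)$$
range over a finite set. Then $F$ carries $f$. Since $\Gamma$ contains a cycle, each $\phi_g$ has trivial stabiliser, by (P5). So $F(g)^{-1}F(gs)$ is determined by $\phi_g$, $\phi_{gs}$, and the orbit of the map $u\mapsto f(g\cdot u)$ on $\Gamma\cup s\cdot\Gamma$. It therefore takes finitely many values, and $F$ is Lipschitz. ∎

**Proposition 5.2.** *If an embedding $f:\Gamma^e\to\Lambda^e$ is carried by a Lipschitz map $F$, then there is a bi-Lipschitz embedding $A_\Gamma\to A_\Lambda$.*

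*Proof.* Let $F$ be $L$-Lipschitz and carry $f$ with constant $D$.

*Step 1: $F$ along a standard line.* We claim that there is $C_0$ such that, for all $g,s,a$ and $u=g\cdot s$,
$$F(gs^a)=f(u)^nF(g)\,r\qquad\text{for some }n\in\mathbb Z\text{ and }|r|\le C_0.\tag{4}$$
Choose distinct neighbours $s',s''$ of $s$. The triple $\theta=(f(g\cdot s'),f(u),f(g\cdot s''))$ is unchanged if $g$ is replaced by $gs^a$. So all entries $w$ of $F(g)^{-1}\cdot\theta$ and of $F(gs^a)^{-1}\cdot\theta$ satisfy $d(1,P_w)\le D$. There are only finitely many such triples. Hence some $r$ of uniformly bounded length sends the second triple to the first. Then $F(g)rF(gs^a)^{-1}$ fixes $\theta$, and (P5) gives (4).

Put $C=2D+C_0$. By (P1), whenever $d(h,P_w)\le D$ and $|r|\le C_0$,
$$\|x(w^bhr)-x(h)-b\delta_w\|_1\le C.\tag{5}$$
In particular, $|n|\le L|a|+C$ in (4).

*Step 2: twisting.* Choose an integer $N$ such that $Q:=N-L-C>4D+3C$. Let $\rho:A_\Gamma\to A_\Lambda$ be the integral of $u\mapsto f(u)^N$. Put
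$$F'(g)=\rho(g)F(g),\qquad f'(u)=\rho(g)\cdot f(u)\quad(g\in P_u).$$
The second formula does not depend on $g$, because the edges of $P_u$ have directions in $\operatorname{St}(u)$. The map $F'$ carries $f'$ with the same constant $D$, and (4) becomes
$$F'(gs^a)=f'(u)^{Na+n}F'(g)\,r.$$

Consider a reduced gallery $g_0,\dots,g_k$, with exponents $a_l$ and directions $u_l$. Put $h_l=F'(g_l)$ and $w_l=f'(u_l)$. By (5), there are integers $b_l$ with
$$\|x(h_l)-x(h_{l-1})-b_l\delta_{w_l}\|_1\le C,\qquad Q|a_l|\le|b_l|\le(N+L+C)|a_l|.\tag{6}$$
Thus $F'$ is Lipschitz. If the $w_l$ are distinct, then
$$d(h_0,h_k)\ge\sum_l(|b_l|-C)\ge(Q-C)\,d(g_0,g_k).$$
It remains to prove that they are distinct.

*Step 3: no repetitions.* Suppose that $w_i=w_j=z$, with $i<j$ and $j-i$ minimal. The $w_l$ with $i<l<j$ are then distinct and different from $z$. Call such a step $l$ *good* if $w_l\sim z$, and *bad* otherwise. Call an index $l\in[i,j-1]$ *near* if $d(h_l,P_z)\le2D$. The indices $i$ and $j-1$ are near.

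If steps $l$ and $l+1$ are both good, then $l$ is near. Indeed, $\operatorname{St}(w_l)\cap\operatorname{St}(w_{l+1})=\{z\}$ by (P4). So a hyperplane separating $h_l$ from $P_z$ misses one of $P_{w_l},P_{w_{l+1}}$. Both of these meet $P_z$, so the hyperplane separates $h_l$ from the one it misses. There are at most $2D$ such hyperplanes.

Suppose that there is a bad step. It lies in $(p,q]$ for consecutive near indices $p<q$. No two consecutive steps in $(p,q]$ are good. If $m\ge1$ of these steps are bad, then $q-p\le2m+1\le3m$. For bad $l$, the function $x_{w_l}$ is constant on $P_z$. Summing over the bad $l\in(p,q]$ and using (P1) and (6), we get
$$4D\ \ge\ \sum_l|x_{w_l}(h_q)-x_{w_l}(h_p)|\ \ge\ mQ-3mC\ >\ 4D.$$
This is impossible, so all steps are good.

For $i<l<j$ we have $\rho(g_l)=w_l^{Na_l}\rho(g_{l-1})$, and $w_l$ commutes with $z$. Therefore
$$f(u_i)=\rho(g_i)^{-1}\cdot z=\rho(g_{j-1})^{-1}\cdot z=f(u_j).$$
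This contradicts (P3) and the injectivity of $f$. ∎

**Proof of Theorem B.** Theorem 4.1 and Lemma 5.1 show that condition 1 implies condition 4. Lemma 5.1 and Proposition 5.2 show that 4 implies 3. Clearly 3 implies 2, and 2 implies 1. ∎

**Remark 5.3.** Let $\Gamma'$ be any finite graph containing a cycle. Repeatedly delete vertices of degree at most one to obtain a leafless graph $\Gamma$. Then $A_{\Gamma'}$ embeds in $A_\Lambda$, coarsely or quasi-isometrically, if and only if $A_\Gamma$ does.

One direction is clear. For the other, $\Gamma$ has girth at least five by Theorem B and (P4). So $\Gamma^e$ has girth at least five and all its degrees are infinite. Any finite induced subgraph of it can therefore be enlarged, as an induced subgraph, by an isolated vertex or by a leaf at a prescribed vertex. Hence $\Gamma'$ is an induced subgraph of $\Gamma^e$, and $A_{\Gamma'}$ is an undistorted subgroup of $A_\Gamma$ by [KK]; see also [BBP2, Proposition 3.1].

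## 6. A rigid graph

In this section $\Lambda$ is any finite graph of girth at least five.

**Lemma 6.1.** *The graph $\Lambda$ is isometrically embedded in $\Lambda^e$, and contains every geodesic of $\Lambda^e$ joining two of its vertices.*

*Proof.* The first claim follows from the type retraction. Let $v$ lie on a geodesic with endpoints in $\Lambda$, and let $w\notin\operatorname{St}(v)$. By (P4), the geodesic meets $\operatorname{St}(w)$ in a subpath, possibly empty. So $v$ is joined to an endpoint by a path avoiding $\operatorname{St}(w)$. By (P2), $x_w[v]=x_w(1)$. As this holds for every such $w$, no hyperplane separates $1$ from $P_v$. Thus $1\in P_v$, which means $v\in\Lambda$. ∎

Let $B$ be the graph with vertex set $\{0,\dots,91\}\times\mathbb Z/5$ and edges
$$(i,x)\sim(i+1,x),\qquad (i,x)\sim(i,x+1)\ \ (i\text{ even}),\qquad (i,x)\sim(i,x+2)\ \ (i\text{ odd}).$$
Call $i$ the *level* of $(i,x)$. Each level is a pentagon, and two consecutive levels span a Petersen graph. A cycle meeting three levels has length at least six. So $B$ has girth five, and each of its edges lies on a pentagon.

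The *anchors* of $B$ are the fifteen vertices $(6j,0)$, for $1\le j\le15$. Their pairwise distances are at least six.

The vertices of degree three form the two end levels, so an automorphism of $B$ either preserves all levels or reverses their order. Reversal sends level $6j$ to level $91-6j$, which contains no anchor. Hence **an automorphism of $B$ that sends anchors to anchors fixes every anchor**.

**Lemma 6.2.** *The image of every embedding $B\to\Lambda^e$ lies in $h\cdot\Lambda$ for some $h\in A_\Lambda$.*

*Proof.* Let $K\subset\Lambda^e$ be a Petersen subgraph and let $w\in\Lambda^e$. Since $K$ has diameter two, (P4) shows that $K\cap\operatorname{St}(w)$ is a closed star of $K$ if $w\in K$, and has at most one vertex otherwise. In either case its complement in $K$ is connected.

By (P2), no hyperplane of direction $w$ separates two of the sets $P_v$ with $v\in K$. Since $w$ was arbitrary, these sets intersect pairwise. By the Helly property they share a vertex $h$, and then $K\subset h\cdot\Lambda$.

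Consecutive Petersen subgraphs of $B$ share a pentagon. By (P5), a pentagon lies in $h\cdot\Lambda$ for at most one $h$. So the same $h$ works for all of them. ∎

## 7. Undecidability

Let $W$ be the right-angled Coxeter group on the pentagon $C_5$. It is the reflection group of a right-angled hyperbolic pentagon. A *domino system* consists of a finite set $\Sigma$ and a symmetric relation $R_s\subset\Sigma\times\Sigma$ for each vertex $s\in C_5$. A *solution* is a map $\kappa:W\to\Sigma$ with
$$(\kappa(w),\kappa(ws))\in R_s\qquad\text{for all }w\in W,\ s\in C_5.$$

Solvability is undecidable. Indeed, by [ABM], emptiness of subshifts of finite type is undecidable for the fundamental group of any closed orientable surface of genus at least two. The group $W$ contains such a subgroup. The same forbidden patterns, imposed on each coset, define a subshift on $W$ which is empty exactly when the original one is. Using patterns on a large ball as symbols turns it into nearest-neighbour relations $R_s$. These may be replaced by $R_s\cap R_s^{-1}$, since $s^2=1$.

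A *shortcut* of a graph embedding is a pair of non-adjacent vertices with adjacent images. The reduction exploits the following mechanism. If a copy of $\Gamma$ in $\Lambda^e$ has a shortcut $\{s,p\}$, then conjugating by the image of $s$ does not move the image of $p$. An embedding of $\Gamma^e$ must therefore switch to a different copy across $s$. We arrange that these forced switches spell out a solution of the domino system.

### 7.1 The graphs

Let $J$ be the disjoint union of $C_5$ and five edges $p_sq_s$, indexed by $s\in C_5$. It has fifteen vertices. Index the anchors of $B$ as $b_y$, for $y\in J$.

**The graph $\Gamma$** is obtained from $B\sqcup J$ by adding, for each $y\in J$, a vertex $\bar y$ adjacent to $b_y$ and $y$. It is leafless, has girth five, and has $460+15+15=490$ vertices. It does not depend on the domino system.

Let $\mathcal K$ be the set of cliques of $C_5$, including the empty one. For $\Delta\in\mathcal K$ and $s\notin\Delta$, put
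$$\Delta*s=\{s\}\cup(\Delta\cap\operatorname{lk}(s)).$$
For $w\in W$, the descent set $\Delta(w)=\{s:|ws|<|w|\}$ belongs to $\mathcal K$. If $s\notin\Delta(w)$, then $\Delta(ws)=\Delta(w)*s$.

Fix a domino system, and put $\mathcal L=(\Sigma\times\mathcal K)\sqcup\{\bullet\}$. A *tile* is a tuple $\tau=(i,a,\Delta,\lambda)$, with $i\in\mathbb Z/2$, $a\in\Sigma$, $\Delta\in\mathcal K$ and $\lambda:V(J)\to\mathcal L$, such that for each $s\in C_5$:

- $\lambda(p_s)=\lambda(q_s)=\bullet$;
- if $s\in\Delta$, then $\lambda(s)=(a,\Delta)$;
- if $s\notin\Delta$, then $\lambda(s)=(a',\Delta*s)$ for some $a'$ with $(a,a')\in R_s$.

Let $J^+$ be $J$ with the five edges $sp_s$ added. Let $M$ be the disjoint union of two copies of $J^+$, with vertices $(y,i)$ for $i\in\mathbb Z/2$. A tile $\tau=(i,a,\Delta,\lambda)$ determines an embedding $\sigma_\tau:J\to M$. It places $C_5$ in copy $i$. It places the edge $p_sq_s$ in copy $i$ if $s\notin\Delta$, and in copy $i+1$ if $s\in\Delta$.

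**The graph $\Lambda$** consists of:

- the graph $M$;
- a vertex $[m,\mu]$ joined to $m$, for each $m\in M$ and $\mu\in\mathcal L$;
- for each tile $\tau=(i,a,\Delta,\lambda)$, a copy $B_\tau$ of $B$, with each anchor $b_y^\tau$ joined to $[\sigma_\tau(y),\lambda(y)]$.

This finite graph is computable from the domino system.

Each anchor has exactly one neighbour outside its copy of $B$. A cycle that meets $B_\tau$ but is not contained in it therefore includes a path in $B_\tau$ between distinct anchors, and has length at least eight. A cycle avoiding all the $B_\tau$ lies in $M$. So $\Lambda$ has girth five, and the components of the union of its pentagons are the $B_\tau$ and the two pentagons of $M$.

Each tile gives an embedding $\phi_\tau:\Gamma\to\Lambda$, defined by
$$B\to B_\tau,\qquad \bar y\mapsto[\sigma_\tau(y),\lambda(y)],\qquad y\mapsto\sigma_\tau(y).$$
Its shortcuts are exactly the pairs $\{s,p_s\}$ with $s\notin\Delta$.

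**Lemma 7.1.** *For every embedding $\phi:\Gamma\to\Lambda^e$ there are $h\in A_\Lambda$ and a tile $\tau$ such that $\phi=h\cdot\phi_\tau$ on $\Gamma\setminus B$.*

*Proof.* By Lemma 6.2, after translating we may assume $\phi(B)\subset\Lambda$. Since $B$ is a connected union of pentagons, $\phi$ maps it isomorphically onto some $B_\tau$.

Consider a simple path in $\Lambda$ of length at most five, whose endpoints lie in $B_\tau$ at distance at least six in $B_\tau$. It must leave $B_\tau$ at one anchor and return at another. It is too short to pass through another copy of $B$. The excursion then takes at least five edges, so the whole path has the form
$$b_y^\tau,\ \phi_\tau(\bar y),\ \phi_\tau(y),\ \phi_\tau(y'),\ \phi_\tau(\bar y'),\ b_{y'}^\tau.\tag{7}$$

Now let $yy'$ be an edge of $J$. The vertices $\phi(b_y),\phi(b_{y'})$ are at distance at least six in $B_\tau$. They are at distance at most five in $\Lambda^e$, and hence in $\Lambda$. So they are anchors, at distance exactly five. As $J$ has no isolated vertex, $\phi$ sends anchors to anchors. Therefore $\phi(b_y)=b_y^\tau$ for all $y$.

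The image of the path $b_y,\bar y,y,y',\bar y',b_{y'}$ is a geodesic of $\Lambda^e$. By Lemma 6.1 it lies in $\Lambda$, so it is the path (7). These paths cover $\Gamma\setminus B$. ∎

### 7.2 An embedding gives a solution

**Proposition 7.2.** *If there is an embedding $f:\Gamma^e\to\Lambda^e$, then the domino system has a solution.*

*Proof.* For $g\in A_\Gamma$, apply Lemma 7.1 to $v\mapsto f(g\cdot v)$. This gives $h_g\in A_\Lambda$ and a tile $(i_g,a_g,\Delta_g,\lambda_g)$.

Let $s\in C_5\setminus\Delta_g$. The embeddings for $g$ and $gs$ agree on $\operatorname{st}(s)$, which consists of $s$, $\bar s$ and the two neighbours of $s$ in $C_5$. Comparing types gives $i_{gs}=i_g=:i$ and $\lambda_{gs}(s)=\lambda_g(s)$. By (P5), $h_g^{-1}h_{gs}$ is a power of the generator $(s,i)$, which commutes with $(p_s,i)$. If $s\notin\Delta_{gs}$, then
$$f(gs\cdot p_s)=h_{gs}\cdot(p_s,i)=h_g\cdot(p_s,i)=f(g\cdot p_s).$$
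This is impossible, since $s$ and $p_s$ do not commute in $A_\Gamma$. So $s\in\Delta_{gs}$, and $(a_{gs},\Delta_{gs})=\lambda_{gs}(s)=\lambda_g(s)$. We have proved that
$$s\notin\Delta_g\quad\Longrightarrow\quad\Delta_{gs}=\Delta_g*s\ \text{ and }\ (a_g,a_{gs})\in R_s.\tag{8}$$

Since $\Delta_1$ is a clique of the pentagon, some $s_0\in C_5$ is neither in $\Delta_1$ nor adjacent to an element of it. By (8), $\Delta_{s_0}=\{s_0\}$. Let $W_0\subset W$ be the set of elements having a reduced word that begins with $s_0$.

For $w\in W$, let $\hat w\in A_\Gamma$ be the positive element spelled by a reduced word for $w$. It is well defined, because such words differ by commutations. Induction using (8) shows that $\Delta_{\hat w}=\Delta(w)$ for $w\in W_0$. By (8) again, $w\mapsto a_{\hat w}$ satisfies the domino condition on every edge within $W_0$.

The set $W_0$ corresponds to a half-plane in the pentagon tiling, so it contains arbitrarily large balls. Translating their centres to the identity and passing to a pointwise convergent subsequence gives a solution on $W$. ∎

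### 7.3 A solution gives an isometric embedding

The next lemma holds for any $\Gamma$ and any triangle-free $\Lambda$.

**Lemma 7.3.** *Let $\Omega$ be a nonempty set with a self-map $\omega\mapsto\omega v$ for each $v\in\Gamma$, such that the maps of adjacent vertices commute. Suppose that there are embeddings $\phi_\omega:\Gamma\to\Lambda$ such that, for all $\omega$ and $v$, the embedding $\phi_{\omega v}$ agrees with $\phi_\omega$ on $\operatorname{st}(v)$ and has no shortcut containing $v$. Then $A_\Gamma$ embeds isometrically in $A_\Lambda$.*

*Proof.* Fix $\omega_0\in\Omega$. If $g$ has reduced word $v_1^{n_1}\cdots v_k^{n_k}$, put $\phi_g=\phi_{\omega_0v_1\cdots v_k}$. This is well defined by (P3).

Say that $g$ *ends in* $v$ if some reduced word for $g$ ends with a power of $v$. Two distinct vertices in which $g$ ends are adjacent. Each coset $g\langle v\rangle$ contains exactly one element that does not end in $v$. Reduced words for its other elements are obtained by appending a power of $v$. Hence:

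(i) the restriction of $\phi_g$ to $\operatorname{st}(v)$ depends only on $g\langle v\rangle$;

(ii) if $g$ ends in $v$, then no shortcut of $\phi_g$ contains $v$.

By (i), $c(g\cdot v)=\phi_g(v)$ is a well-defined adjacency-preserving map $\Gamma^e\to\Lambda$. Let $F:A_\Gamma\to A_\Lambda$ be its integral. It sends a gallery with word $\prod v_l^{n_l}$ and directions $u_l$ to a gallery with word $\prod t_l^{n_l}$, where $t_l=c(u_l)$. By (P3), it suffices to show that reduced galleries have reduced images.

Take a counterexample $g_0,\dots,g_k$ with $k$ minimal. Then $t_1=t_k$, and $t_l\sim t_1$ for $1<l<k$. Since $\phi_{g_1}$ is injective, $k\ge3$.

If $v_1\sim v_2$, we could interchange the first two syllables and then drop the first step, obtaining a shorter counterexample. So $\{v_1,v_2\}$ is a shortcut of $\phi_{g_1}$. Similarly, $\{v_{k-1},v_k\}$ is a shortcut of $\phi_{g_{k-1}}$. By (ii), $g_1$ does not end in $v_2$, and $g_{k-1}$ does not end in $v_{k-1}$.

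The first of these statements implies that $g_2$ ends in $v_2$. For $2\le l\le k-2$, the distinct vertices $v_l,v_{l+1}$ are not adjacent, since otherwise $t_1,t_l,t_{l+1}$ would form a triangle. So if $g_l$ ends in $v_l$, then it does not end in $v_{l+1}$, and $g_{l+1}$ ends in $v_{l+1}$. By induction $g_{k-1}$ ends in $v_{k-1}$, a contradiction. ∎

**Proposition 7.4.** *If the domino system has a solution $\kappa$, then $A_\Gamma$ embeds isometrically in $A_\Lambda$.*

*Proof.* Write $w\vee s$ for the longer of $w$ and $ws$. Let $\Omega=\mathbb Z/2\times W$. To $(i,w)\in\Omega$ associate the embedding $\phi_\tau$ of the tile
$$\tau=(i,\kappa(w),\Delta(w),\lambda),\qquad \lambda(s)=\big(\kappa(w\vee s),\Delta(w\vee s)\big).$$
For $s\in C_5$, define
$$(i,w)s=(i,w\vee s),\qquad (i,w)p_s=\begin{cases}(i+1,s)&\text{if }s\notin\Delta(w),\\(i,w)&\text{if }s\in\Delta(w).\end{cases}$$
Let all other vertices of $\Gamma$ act as the identity. We check the hypotheses of Lemma 7.3.

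For adjacent $s,t\in C_5$, both $(w\vee s)\vee t$ and $(w\vee t)\vee s$ equal the longest element of $w\langle s,t\rangle$. Every other edge of $\Gamma$ has an endpoint acting as the identity. So the maps of adjacent vertices commute.

Applying $s$ preserves $i$ and $\lambda(s)$, and hence preserves the embedding on $\operatorname{st}(s)$. Afterwards $s$ is a descent, so no shortcut contains $s$.

If $s\in\Delta(w)$, applying $p_s$ changes nothing, and no shortcut contains $p_s$. If $s\notin\Delta(w)$, the tiles of $(i,w)$ and $(i+1,s)$ both place $p_sq_s$ in copy $i$. They therefore agree on $\operatorname{st}(p_s)=\{p_s,q_s,\bar p_s\}$. The second has no shortcut containing $p_s$, because $s\in\Delta(s)$.

The remaining vertices never belong to a shortcut. So Lemma 7.3 applies. ∎

**Proof of Theorem A.** A solution gives an isometric embedding, by Proposition 7.4. Isometric embeddings are quasi-isometric, and quasi-isometric embeddings are coarse. A coarse embedding gives an embedding of extension graphs, by Theorem 4.1. That gives a solution, by Proposition 7.2. So each of the four properties in Theorem A is equivalent to solvability of the domino system, which is undecidable. ∎

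In none of these examples is $A_\Gamma$ a subgroup of $A_\Lambda$. Every tile has a shortcut, so by Lemma 7.1 the graph $\Gamma$ is never an induced subgraph of $\Lambda^e$.

## 8. An embedding of extension graphs is not enough

We now prove Theorem C, using new graphs $\Gamma$ and $\Lambda$.

Let $w_1,w_2$ be two anchors of $B$. Obtain $\Lambda$ from $B$ by adding a path $w_1,v_1,v_2,w_2$ with two new vertices. It has girth five, and all its pentagons lie in $B$.

Let $\Gamma_0$ be $\Lambda$ with the edge $v_1v_2$ deleted. For $i=1,2$, glue a copy $\Gamma_i$ of $\Lambda$ to $\Gamma_0$ along $\operatorname{st}(w_i)$. Call the result $\Gamma$, and let $\pi:\Gamma\to\Lambda$ be the natural map. In $\Gamma$, the names $v_i,w_i$ refer to the vertices of $\Gamma_0$. The vertex $v_i$ has degree two, and both its edges lie in $\Gamma_i$. Both $\Gamma$ and $\Lambda$ are leafless.

### 8.1 There is no coarse embedding

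We claim that every embedding $\phi:\Gamma\to\Lambda^e$ satisfies $\phi(v_1)\sim\phi(v_2)$.

By Lemma 6.2, the copy of $B$ in $\Gamma_j$ maps isomorphically onto some $h_j\cdot B$. We may assume $h_0=1$. Fix $i\in\{1,2\}$. The map $h_i^{-1}\cdot\phi$ sends the endpoints of the added path of $\Gamma_i$ to vertices at distance at least six in $B$ and at most three in $\Lambda$. These must be $w_1,w_2$, in some order. By Lemma 6.1, the path maps onto the added path of $\Lambda$. So, for some $j=j(i)$,
$$\phi(w_i)=h_i\cdot w_j,\qquad\phi(v_i)=h_i\cdot v_j.$$

The star of $w_i$ within $B$ is shared by $\Gamma_0$ and $\Gamma_i$. Its image lies in both $B$ and $h_i\cdot B$. Comparing types, $h_i$ fixes this image pointwise and $\phi(w_i)=w_j$. By (P5), $h_i$ is a power of $w_j$. So $\phi(v_i)=v_{j(i)}$. Injectivity gives $j(1)\ne j(2)$, which proves the claim.

Suppose that an embedding $f:\Gamma^e\to\Lambda^e$ has finite local complexity. Then there are $m\ne n$ and $h\in A_\Lambda$ with
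$$f(v_1^n\cdot y)=h\cdot f(v_1^m\cdot y)\qquad\text{for all }y\in\Gamma.$$
The element $h$ fixes $f(\operatorname{st}(v_1))$ pointwise, so it is a power of $f(v_1)$. By the claim, $f(v_1^m\cdot v_2)$ is adjacent to $f(v_1)$, so $h$ fixes it too. Thus $f(v_1^n\cdot v_2)=f(v_1^m\cdot v_2)$, contradicting injectivity. By Theorem B, $A_\Gamma$ does not coarsely embed in $A_\Lambda$.

### 8.2 There is an embedding of extension graphs

We use a model of $\Lambda^e$ with more visible symmetry. Let $G$ be the graph product over $\Lambda$ with vertex groups
$$G_{w_i}=\langle w_i\rangle\oplus\bigoplus_{n\in\mathbb Z}\langle\epsilon_{i,n}\rangle\quad(i=1,2),\qquad G_t=\langle t\rangle\quad\text{otherwise},$$
where all the cyclic groups are infinite. Let $\mathcal E$ have vertices $g\cdot t:=gG_tg^{-1}$, and edges $\{g\cdot t,g\cdot t'\}$ for $t\sim t'$. The vertex $z=g\cdot t$ corresponds to the coset $P_z=gG_{\operatorname{st}(t)}$.

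Choose bijections $G_t\to\langle t\rangle$ preserving identities. Applied to the syllables of reduced words, they give a bijection $G\to A_\Lambda$. It matches cosets of $G_t$ with cosets of $\langle t\rangle$, and hence cosets of $G_{\operatorname{st}(t)}$ with cosets of $A_{\operatorname{st}(t)}$. So $\mathcal E\cong\Lambda^e$.

Define coordinates as in Section 2, now with values in the vertex groups, written additively. That is, multiplying $g$ on the right by $c\in G_t$ adds $c$ to $x_{g\cdot t}$ and changes no other coordinate. As in (P2), $x_w$ has a constant value $x_w[z]$ on $P_z$ for $z\notin\operatorname{St}(w)$, and these values agree on adjacent vertices.

*The map.* Let $\theta_i$ be the automorphism of $G$ sending $\epsilon_{i,n}$ to $\epsilon_{i,n+1}$ and fixing all other generators. The group $\hat G=G\rtimes\langle\theta_1,\theta_2\rangle$ acts on $\mathcal E$. Put $\epsilon_0=1$ and $\epsilon_i=\epsilon_{i,0}$. For $y\in\Gamma_j$, define
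$$\phi(y)=\epsilon_j\cdot\pi(y)\in\mathcal E,\qquad \psi(y)=\epsilon_j\,\pi(y)\,\epsilon_j^{-1}\in\hat G,$$
with the two exceptions
$$\psi(v_i)=\epsilon_i\,v_i\theta_i\,\epsilon_i^{-1}\qquad(i=1,2).$$
These definitions agree on the overlaps. Each $\theta_i$ commutes with the generators $t\in\Lambda$, and all edges at $v_i$ lie in $\Gamma_i$. Hence $\psi$ extends to a homomorphism $A_\Gamma\to\hat G$, and $\psi(y)$ fixes $\phi(\operatorname{st}(y))$ pointwise. So
$$f(g\cdot y)=\psi(g)\cdot\phi(y)$$
is a well-defined, equivariant, adjacency-preserving map $\Gamma^e\to\mathcal E$. We must show that it is injective.

*Two local facts.* For $y\notin\operatorname{st}(w_i)$ we have $\phi(y)\notin\operatorname{St}(w_i)$. If $y\in\Gamma_0\cup\Gamma_i$, this follows from types. Otherwise it follows from $x_{w_{3-i}}[\phi(y)]=\epsilon_{3-i}\ne0=x_{w_{3-i}}[w_i]$. For such $y$, the value $x_{w_i}[\phi(y)]$ is $\epsilon_i$ if $y\in\Gamma_i$, and is $0$ otherwise. Consequently:

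(a) $\phi$ is an embedding, and its only shortcut is $\{v_1,v_2\}$.

For $a\ne0$, the vertex $z_a:=f(v_1^a\cdot v_2)$ equals $\epsilon_{1,0}\epsilon_{1,a}^{-1}\cdot v_2$. So $x_{w_1}[z_a]=\epsilon_{1,0}-\epsilon_{1,a}$, which is neither $0$ nor $\epsilon_1$. With (P4), this gives:

(b) $\operatorname{St}(z_a)\cap\phi(\Gamma)\subset\operatorname{St}(z_a)\cap\operatorname{St}(w_1)=\{\phi(v_1)\}$.

The same holds with the indices 1 and 2 interchanged.

*Injectivity.* Suppose that $f(u)=f(u')=z$ with $u\ne u'$. Choose such a pair, and a gallery $g_0,\dots,g_k$ from $P_u$ to $P_{u'}$, with $k$ minimal. By (a), $k\ge1$. Let $u_l$ and $a_l$ be its directions and exponents. Minimality implies that the gallery is reduced, that the vertices $f(u_l)$ are distinct and different from $z$, and that $u_1\notin\operatorname{St}(u)$.

Let $F(g)\in G$ be the first component of $\psi(g)$. Let $\bar x_w$ be the integer coordinate obtained from $x_w$ by killing all the $\epsilon_{i,n}$. The definition of $\psi$ gives
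$$F(gy^a)=F(g)\,\eta\,\pi(y)^a\,\eta',\qquad F(g)\eta\in P_{f(g\cdot y)},$$
where each of $\eta,\eta'$ is trivial or of the form $\epsilon_{i,n}^{\pm1}$. Right multiplication by these elements changes no $\bar x_w$.

So step $l$ changes $\bar x_{f(u_l)}\circ F$ by $a_l$, and changes no other $\bar x_w\circ F$. Also, $F(g_0)$ and $F(g_k)$ have the same $\bar x$-coordinates as points of $P_z$. Hence $\bar x_{f(u_l)}$ is nonconstant on $P_z$, and $f(u_l)\sim z$ for every $l$.

In particular $f(u_1)\sim f(u)$, although $u_1\not\sim u$. By (a), $\{u,u_1\}=g_0\cdot\{v_1,v_2\}$. By symmetry and equivariance, we may assume that $g_1=1$, $g_0=v_1^a$ with $a\neq0$, and $u=v_1^a\cdot v_2$. Then $u_1=v_1$ and $z=z_a$.

Let $y=u_2$ if $k\ge2$, and $y=u'$ if $k=1$. Then $y\in\Gamma\setminus\{v_1\}$ and $\phi(y)\in\operatorname{St}(z_a)$, contradicting (b).

Thus $\Gamma^e$ embeds in $\mathcal E\cong\Lambda^e$. In particular $\Gamma$ has girth five, by (P4). This completes the proof of Theorem C. ∎
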